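# The sharp range of Lerner's inequality for centered maximal operators

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K\subset\mathbb R^d$ be an origin-symmetric convex body. Put $\mu_r=1_{rK}/|rK|$ and $M_Kf=\sup_{r>0}\mu_r*|f|$. For $1<p<\infty$, *Lerner's inequality* is the statement that, for some $\varepsilon>0$,
$$\|M_Kf\|_p\ge(1+\varepsilon)\|f\|_p\qquad\text{for all }f\in L^p(\mathbb R^d).\tag{$L_p$}$$

**Known results.** The uncentered analogue holds for all $p$, by Lerner [L] for $d=1$ and by Ivanisvili, Jaye and Nazarov [IJN] in general. For the Euclidean unit ball $B$, Korry [Ko] showed that $M_B$ has a nonzero fixed point in $L^p$ exactly when $d\ge3$ and $p>d/(d-2)$. Thus $(L_p)$ fails in that range.

Ivanisvili and Zbarsky [IZ] posed the problem of finding all pairs $(p,d)$ for which $(L_p)$ holds, and proved it for $d=1$, $p<2$. It was then proved for all $p$ by Pérez Lázaro [P] for $d=1$ and by Zbarsky [Z] for $d\le2$. For $d\ge3$ it was known only for $p$ sufficiently close to $1$.

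For $d\ge 3$, Zbarsky also showed that no $M_K$ has a nonzero fixed point in $L^p$ with $p\le d/(d-2)$, and that for generic $K$ this remains true for slightly larger $p$. He asked whether the ball is, up to linear maps, the only body with fixed points for all $p>d/(d-2)$. To my knowledge, the existence of fixed points in some $L^p$, $p<\infty$, was also open for general $K$.

**New results.** The first theorem solves the problem of [IZ].

**Theorem 1.** *For the Euclidean ball, $(L_p)$ holds if and only if $p(d-2)<d$. In this range it holds for every $K$, with $\varepsilon$ depending only on $p$ and $d$.*

For general bodies, let $\mathcal S_K=\{u\in L^1_{\rm loc}:M_Ku=u\text{ a.e.}\}$, and define
$$p_K=\sup\{p\ge1:\mathcal S_K\subset L^p_{\rm loc}\},\qquad q_K=\inf\{p>1:\mathcal S_K\cap L^p\neq\{0\}\}.$$

**Theorem 2.** *For every $K$ and $1<p<\infty$,*
$$(L_p)\iff\mathcal S_K\subset L^p_{\rm loc}\iff p<p_K.$$

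**Theorem 3.** *There is an absolute constant $C$ such that, for all $d\ge3$ and all $K\subset\mathbb R^d$,*
$$\frac d{d-2}\le p_K\le q_K\le1+C\,\frac{\log^2d}{d^{1/6}}.$$
*The first inequality is an equality if and only if $K$ is an ellipsoid.*

The equality case answers Zbarsky's question. The upper bound shows that for each $p>1$, in all sufficiently high dimensions, *every* operator $M_K$ has a nonzero fixed point in $L^p$.

The two exponents can differ, so fixed points in $L^p$ are not the only obstruction to $(L_p)$.

**Theorem 4.** *If $K=[-1,1]\times B^{d-1}$ and $d$ is large, then $p_K<q_K$.*

The constant $\varepsilon$ comes from a compactness argument and is not explicit. I do not claim that the rate $d^{-1/6}\log^2d$ is optimal.

## 2. Preliminaries

Write $\langle f\rangle_E$ for the average of $f$ over $E$, and let $Y$ be uniformly distributed in $K$. All four theorems are invariant under linear maps. We therefore assume that $K$ is *isotropic*, meaning $\mathbb E\,Y_iY_j=\delta_{ij}$.

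**Marginals.** Let $\xi=|Y\cdot\theta|$ with $|\theta|=1$. The density of $\xi$ is nonincreasing, so its law is a mixture of uniform laws on intervals $[0,L]$. In particular $\operatorname{ess\,sup}\xi\ge\sqrt3$.

We use the classical Berwald comparison. Let $\mathbb P(\zeta>t)=(1-t/c_d)_+^d$ with $c_d^2=(d+1)(d+2)/2$, so that $\mathbb E\zeta^2=1=\mathbb E\xi^2$. By Brunn–Minkowski, $\mathbb P(\xi>t)^{1/d}$ is concave where it is positive. Hence $\mathbb P(\xi>t)-\mathbb P(\zeta>t)$ is first nonnegative and then nonpositive. It follows that $\mathbb E\varphi(\xi^2)\le\mathbb E\varphi(\zeta^2)$ for convex $\varphi$. With $H_d=\sum_{j\le d}1/j$, we obtain
$$\mathbb E\xi^4\le\kappa_d:=\frac{6(d+1)(d+2)}{(d+3)(d+4)},\qquad \mathbb E\log\xi^2\ge\log c_d^2-2H_d,\tag{1}$$
$$\sqrt3B\subset K\subset c_dB\subset2dB.\tag{2}$$
By (2) and Blaschke's theorem, the isotropic bodies in $\mathbb R^d$ form a compact family.

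**Fixed points.** A nonnegative $u\in L^1_{\rm loc}$ lies in $\mathcal S_K$ if and only if $\mu_r*u\le u$ a.e. for each $r$. So $\mathcal S_K$ is a convex cone that contains the nonnegative constants. It is closed under translations, dilations, minima and $L^1_{\rm loc}$ limits.

As observed in [Z], its elements are superharmonic. Indeed, for a test function $\chi\ge0$,
$$0\ge r^{-2}\int u\,(\mu_r*\chi-\chi)\longrightarrow\tfrac12\int u\,\Delta\chi\qquad(r\to0).$$
We use the superharmonic representative, for which $\mu_r*u\le u$ everywhere. Its averages over concentric balls decrease with the radius, so
$$\langle u\rangle_{RQ}\le C_d\langle u\rangle_Q\qquad\text{for all cubes }Q\text{ and }R\ge1.\tag{3}$$
If $d\le2$, then $u$ is constant. If $d\ge3$, the Riesz decomposition gives $u=c+G*\nu$. Here $c\ge0$, $\nu$ is a positive measure, and $G$ is the multiple of $|x|^{2-d}$ with $-\Delta G=\delta_0$.

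## 3. Proof of Theorem 2

**Lemma 5.** *Let $K_n\to K$ be isotropic bodies, and let $f_n,g_n\ge0$ satisfy $M_{K_n}f_n\le f_n+g_n$. Suppose that $(f_n)$ is bounded in $L^1_{\rm loc}$ and $g_n\to0$ in $L^1_{\rm loc}$. Then a subsequence of $(f_n)$ converges in $L^1_{\rm loc}$ to an element of $\mathcal S_K$.*

*Proof.* Let $\mu_r^n$ be the kernels of $K_n$. The hypothesis gives
$$|f_n-\mu^n_r*f_n|\le f_n-\mu^n_r*f_n+2g_n.$$
So for a test function $\chi\ge0$ and $r\le1$,
$$\int\chi|f_n-\mu_r^n*f_n|\le\int f_n(\chi-\mu_r^n*\chi)+2\int\chi g_n\le C_\chi r+o(1).$$
For fixed $r$, the kernels $\mu_r^n$ converge to $\mu_r$ in $L^1$ and have uniformly bounded supports. By the Kolmogorov–Riesz theorem, $(\mu_r^n*f_n)_n$ is precompact in $L^1_{\rm loc}$. Since $r$ is arbitrary, so is $(f_n)$. Every limit $u$ satisfies $\mu_r*u\le u$. ∎

Consider the reverse Hölder inequality
$$\langle u^q\rangle_Q^{1/q}\le A\langle u\rangle_Q\qquad\text{for all }u\in\mathcal S_K\text{ and all cubes }Q.\tag{$R_q$}$$
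The next proof uses the approximation idea of Caffarelli and Peral [CP]. A different compactness argument appears in [IJN].

**Proposition 6.** *Suppose $(R_q)$ holds with one constant $A$ on a compact family $\mathcal K$ of isotropic bodies. Then for $1<p<q$, $(L_p)$ holds with one $\varepsilon$ for all $K\in\mathcal K$.*

*Proof.* We claim that for each $L\ge1$ there is $\eta>0$ with the following property. If $K\in\mathcal K$, $f,g\ge0$, $M_Kf\le f+g$, and $\langle f+g/\eta\rangle_{RQ}\le1$ for all $R\ge1$, then
$$\langle(f-L)_+\rangle_Q\le2A^qL^{1-q}.\tag{4}$$
We may take $Q$ to be the unit cube. If the claim failed for $\eta=1/n$ and every $n$, Lemma 5 would give $K\in\mathcal K$ and $u\in\mathcal S_K$ with $\langle u\rangle_Q\le1$ and $\langle(u-L)_+\rangle_Q\ge2A^qL^{1-q}$. This contradicts $(R_q)$, because $(u-L)_+\le L^{1-q}u^q$.

Now take $0\le f\in L^p$, and put $g=M_Kf-f$ and $F=f+g/\eta$. Let $\mathcal N$ be the uncentered maximal operator over cubes, and let $\Omega_\lambda=\{\mathcal NF>\lambda\}$. Outside $\Omega_\lambda$ we have $f\le\lambda$ a.e.

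A fixed dilate of each Whitney cube $Q$ of $\Omega_\lambda$ meets the complement of $\Omega_\lambda$. Hence $\langle F\rangle_{RQ}\le b\lambda$ for all $R\ge1$, where $b=b(d)\ge1$. Apply (4) to $f/(b\lambda)$ and $g/(b\lambda)$, and sum over the Whitney cubes:
$$\int(f-bL\lambda)_+\le2A^qL^{1-q}\,b\lambda\,|\Omega_\lambda|.$$
Multiply by $\lambda^{p-2}$ and integrate over $\lambda>0$. Since $\mathcal N$ is bounded on $L^p$, this gives
$$\|f\|_p^p\le C(d,p)A^qL^{p-q}\|F\|_p^p.$$
Choose $L$ so that the coefficient is at most $2^{-p}$. Then $2\|f\|_p\le\|f\|_p+\|g\|_p/\eta$, and therefore
$$\|M_Kf\|_p^p\ge\|f\|_p^p+\|g\|_p^p\ge(1+\eta^p)\|f\|_p^p.\qquad∎$$

*Proof of Theorem 2.* Suppose $\mathcal S_K\subset L^p_{\rm loc}$. Then $(R_p)$ holds. Otherwise there would be $u_n\in\mathcal S_K$ with $\langle u_n\rangle_Q=1$ and $\|u_n\|_{L^p(Q)}\ge4^n$ on the unit cube. By (3), $\sum2^{-n}u_n$ would then lie in $\mathcal S_K\setminus L^p_{\rm loc}$.

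Gehring's lemma [G] says that a reverse Hölder inequality on all cubes implies one with a larger exponent, with constants depending only on $d,p,A$. So $(R_q)$ holds for some $q>p$. This gives $p<p_K$, and Proposition 6 gives $(L_p)$. Clearly $p<p_K$ implies $\mathcal S_K\subset L^p_{\rm loc}$.

It remains to assume $(L_p)$ and show that each $u\in\mathcal S_K$ is in $L^p_{\rm loc}$. Put $f=e^{-|x|}\min(u,k)$. For $r\le\delta$, (2) gives $\mu_r*f\le e^{2d\delta}f$. The function $\sigma=\sup_{r>\delta}\mu_r$ is bounded and is $O(|x|^{-d})$, so it lies in $L^p$. Hence
$$(1+\varepsilon)\|f\|_p\le e^{2d\delta}\|f\|_p+\|\sigma\|_p\|f\|_1.$$
Fixing a small $\delta$, we get $\|f\|_p\le C\|e^{-|x|}u\|_1$, which is finite by (3). Let $k\to\infty$. ∎

## 4. The exponent $d/(d-2)$ and ellipsoids

Let $d\ge3$ and $u=c+G*\nu\in\mathcal S_K$. The function $\Gamma=G*1_B/|B|$ is positive and radially decreasing, and it equals $G$ outside $B$. Define
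$$m_u(x,r)=r^{d-2}\langle u\rangle_{B(x,r)}=cr^{d-2}+\int\Gamma\Big(\frac{x-y}r\Big)\,d\nu(y).$$
Then $m_u(x,r)$ is nondecreasing in $r$, and $\nu(B(x,r))\le C_d\,m_u(x,r)$.

**Lemma 7.** *Let $0\le\delta<d-2$. Suppose $m_u(x,r)\le2r^\delta m_u(x,1)$ for all $u\in\mathcal S_K$, all $x$ and all $r\le1$. Then $(R_q)$ holds for $1<q<\frac{d-\delta}{d-2-\delta}$, with $A=A(d,q,\delta)$.*

*Proof.* Let $Q$ be the unit cube and normalize $\langle u\rangle_Q=1$. By (3), $m_u(x,1)\le C$ on $Q$ and $\nu(3Q)\le C$. Let $N$ be the Hardy–Littlewood maximal function of $\nu|_{3Q}$. For $x\in Q$ we use Hedberg's splitting [H]:
$$u(x)\le C+C\int_0^1\nu(B(x,r))\,r^{1-d}\,dr\le C+C\int_0^1\min\big(r^dN(x),r^\delta\big)\,r^{1-d}\,dr.$$
The last integral is at most $CN(x)^{(d-2-\delta)/(d-\delta)}$. The bound $|\{N>\lambda\}|\le C/\lambda$ finishes the proof. ∎

*Proof of Theorem 1.* If $d\le2$, then $(R_q)$ holds for all $q$ with $A=1$. If $d\ge3$, Lemma 7 applies to every $K$ with $\delta=0$. In both cases, apply Proposition 6 to the family of all isotropic bodies.

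For $d\geq3$ we have $G\in\mathcal S_B\setminus L^{d/(d-2)}_{\rm loc}$. By Theorem 2, $(L_p)$ fails for the ball when $p\ge d/(d-2)$. ∎

Thus $p_K\ge d/(d-2)$, with equality for ellipsoids. Also $p_K\le q_K$, because a nonzero fixed point in $L^p$ violates $(L_p)$.

**Lemma 8.** *If $K$ is isotropic and $G\in\mathcal S_K$, then $K$ is a ball.*

*Proof.* We have $\mu_1*G\le G$. By Newton's theorem, the two sides have equal averages on all large spheres centered at $0$. So they agree near infinity, and by analyticity on the connected set $\mathbb R^d\setminus K$.

Equality of these potentials is known to characterize balls [ASZ]. Here is a short proof using Kuran's test function [Ku]. Let $B'$ be the largest ball in $K$ centered at $0$, and take $z\in\partial B'\cap\partial K$. Since $\mu_1*G$ is $C^1$, its value and gradient at $z$ agree with those of $G$. Hence the function
$$P(y)=\frac{|z|^2-|y|^2}{|z-y|^d}=-|z-y|^{2-d}+\frac{2z\cdot(z-y)}{|z-y|^d}$$
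satisfies $\langle P\rangle_K=P(0)$. For the same reason $\langle P\rangle_{B'}=P(0)$. But $P\le0<P(0)$ outside $B'$, so $|K\setminus B'|=0$. ∎

*The equality case of Theorem 3.* Let $K$ be isotropic and not a ball. We claim that for some $\Lambda>1$,
$$m_u(x,\Lambda r)\ge2m_u(x,r)\qquad\text{for all }u\in\mathcal S_K,\ x\in\mathbb R^d,\ r>0.\tag{5}$$
Otherwise there are $u_n\in\mathcal S_K$ with $m_{u_n}(0,1)=1$ and $m_{u_n}(0,n)<2$. By (3) and Lemma 5, a subsequence converges to some $u=c+G*\nu\in\mathcal S_K$ with $m_u(0,1)=1$ and $\sup_rm_u(0,r)\le2$.

Thus $c=0$ and $0<\nu(\mathbb R^d)<\infty$. It follows that $R^{d-2}u(R\,\cdot)\to\nu(\mathbb R^d)\,G$ in $L^1_{\rm loc}$ as $R\to\infty$. Hence $G\in\mathcal S_K$, contradicting Lemma 8.

Iterating (5) gives the hypothesis of Lemma 7 for some $\delta>0$. Therefore $p_K\ge\frac{d-\delta}{d-2-\delta}>\frac d{d-2}$. ∎

## 5. Fixed points exist in every dimension $d\ge3$

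**Proposition 9.** *For each $d\ge3$ there is $\alpha>0$ such that $|x|^{-\alpha}\in\mathcal S_K$ for every isotropic $K\subset\mathbb R^d$. Consequently $q_K\le d/\alpha$.*

Small negative powers are standard Lyapunov functions for random walks far from the origin; see for example [PPS]. Here the averaging inequality is needed at every distance. It comes from the following lemma.

**Lemma 10.** *For $d\ge3$ and $x\ne0$ we have $\mathbb E\log(|x+Y|/|x|)>0$. For fixed $d$, the lower bound is uniform in $K$ and in $|x|$ on compact subsets of $(0,\infty)$.*

*Proof.* Rotate so that $x=|x|e_1$. Put $Z=Y/|x|$, $s=|x|^{-2}$, $a=Z_1^2$ and $b=|Z|^2-a$. By symmetry, $\Psi:=\mathbb E\log|e_1+Z|^2$ equals $\frac12\mathbb E\log D$, where
$$D=|e_1+Z|^2|e_1-Z|^2=(1-a-b)^2+4b=(1-a)^2+2b(1+a)+b^2.$$
We bound $\Psi$ from below in three ranges of $s$. Each bound is continuous in $s$ and independent of $K$.

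**Large $s$.** Let $\theta$ be uniform on the unit sphere of a subspace of $e_1^\perp$ of dimension $n=\min(d-1,4)$. Then
$$\log b\ge\mathbb E_\theta\log(Z\cdot\theta)^2+l_n,\qquad l_2=\log4,\quad l_3=2,\quad l_4=1+\log4.$$
Use $D\ge4b$, (1), and $H_d\le\log(d+1)+\gamma$, where $\gamma$ is Euler's constant. We get $\Psi\ge\frac12\log(4\lambda_ds)$, where
$$\lambda_3=40e^{-11/3}>1.02,\qquad\lambda_4=15e^{-13/6}>1.7,\qquad\lambda_d=2e^{1-2\gamma}>1.7\quad(d\ge5).$$
This settles $s\ge1/4$ for $d=3$, and $s\ge3/20$ for $d\ge4$.

**Small $s$.** Put $\tilde D=D/(1+b)^2$ and $\ell=-\frac12\log\tilde D$, so that $\Psi=\mathbb E\log(1+b)-\mathbb E\ell$. Averaging (1) over the unit sphere of $e_1^\perp$ gives
$$\mathbb Eb^2\le\tfrac13(d^2-1)\kappa_ds^2\le2(d-1)^2s^2=2(\mathbb Eb)^2.$$
The function $\log(1+t)/t$ is convex and decreasing. Jensen's inequality with weight $b/\mathbb Eb$ therefore gives
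$$\mathbb E\log(1+b)\ge\tfrac12\log\big(1+2(d-1)s\big).\tag{6}$$

Next, $\tilde D\ge\min(1,(1-a)^2)$, so $\ell\le\log^+\frac1{|1-a|}$. We claim that
$$I(L):=\int_0^L\log^+\frac1{|1-t^2|}\,dt\le\frac{L^3+L^5}3.$$
For $L\le1$, the power series gives $I(L)\le\frac13L^3+(I(1)-\frac13)L^5$, and $I(1)=2-\log4<0.62$. For $L=1+h$ with $h>0$,
$$I(L)\le I(1)+\tfrac83h+\int_0^\infty\Big(\log\frac1{2v}-\frac83\Big)_+dv=I(1)+\tfrac12e^{-8/3}+\tfrac83h<\tfrac23+\tfrac83h\le\frac{L^3+L^5}3.$$
The law of $|Z_1|$ is a mixture of uniform laws on intervals $[0,L]$, so the claim gives $\mathbb E\ell\le\mathbb E(a+\frac53a^2)$. Therefore
$$\Psi\ge\tfrac12\log\big(1+2(d-1)s\big)-s-\tfrac53\kappa_ds^2.$$
The right side is concave in $s$ and vanishes at $0$. It is positive at the following points.

- For $d=3$ and $s=1/8$, it exceeds $0.202-0.200$.
- For $d=4$ and $s=3/20$, it exceeds $0.32-0.28$.
- For $d\ge5$ and $s=3/20$, it exceeds $0.39-0.375$, since $\kappa_d<6$.

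So it is positive for all smaller $s>0$ as well.

**The remaining range: $d=3$ and $1/8\le s\le1/4$.** Put $E=e^{-8a/3}$, so that $\ell-\frac43a=\frac12\log(E/\tilde D)$.

If $a\le4/9$ or $a\ge1.21$, then $|1-a|\ge e^{-4a/3}$. This follows by checking the endpoints and using convexity and monotonicity, respectively. So $\tilde D\ge E$ for such $a$.

For $a\ge4/9$ we claim that $\tilde D\ge E\min(1,40b)$. The function $e^{8a/3}\big((\frac{39}{40}-a)^2+\frac1{10}\big)$ has critical points $a=\frac{39}{40}-\frac{3\pm\sqrt{2.6}}8$. Its minimum on $[4/9,\infty)$ is attained at $a=0.801\ldots$ and equals $1.10\ldots>(41/40)^2$. This proves the claim at $b=1/40$.

In terms of $w=1/(1+b)$ we have $\tilde D=1+2aw-(4a-a^2)w^2$. We only need the claim for $4/9\le a\le1.21$. There this expression is concave in $w$, equals $1$ at $w=0$, and is nonnegative at $w=1$. So the claim follows for all $b$.

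Now regard $a,b,\ell$ as functions of $z\in\mathbb R^3$. We have shown that
$$\int_{\mathbb R^3}\big(\ell-\tfrac43a\big)_+\,dz\le2\Big(\frac{11}{10}-\frac23\Big)\pi\int_0^{1/40}\frac12\log\frac1{40b}\,db=\frac{13\pi}{1200}.$$
By (2), the density of $Z$ is at most $(4\sqrt3\,\pi s^{3/2})^{-1}$. Together with (6), this gives
$$4\sqrt3\,s^{3/2}\,\Psi\ge4\sqrt3\,s^{3/2}\Big(\tfrac12\log(1+4s)-\tfrac43s\Big)-\frac{13}{1200}.$$
The first term on the right is log-concave on $[1/8,1/4]$, with endpoint values $0.01104\ldots$ and $0.01146\ldots$. Both exceed $13/1200=0.01083\ldots$. ∎

*Proof of Proposition 9.* By homogeneity it suffices to prove $\mathbb E|x+Y|^{-\alpha}\le|x|^{-\alpha}$ for all $x\neq0$. Let $0<\alpha\le1/2$.

For $|x|\ge R_d$ with $R_d$ large, Taylor's formula gives
$$\mathbb E|x+Y|^{-\alpha}-|x|^{-\alpha}\le-\tfrac\alpha2(d-2-\alpha)|x|^{-\alpha-2}+C_d\,\alpha|x|^{-\alpha-4}\le0.$$
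By (2), $\mathbb E|x+Y|^{-1}\le1/r_d$ for some $r_d>0$. So Jensen's inequality settles the range $|x|\le r_d$.

For $r_d\le|x|\le R_d$, put $X=\log(|x+Y|/|x|)$. Then $\mathbb Ee^{|X|}\le C_d$, and $\mathbb EX$ is bounded below by Lemma 10. Hence
$$\mathbb Ee^{-\alpha X}\le1-\alpha\,\mathbb EX+\alpha^2\,\mathbb Ee^{|X|}\le1$$
for small $\alpha=\alpha(d)$.

Finally, $\min(1,|x|^{-\alpha})\in\mathcal S_K\cap L^p$ for $p>d/\alpha$. ∎

## 6. Fixed points in high dimensions

We now prove the upper bound in Theorem 3. By Proposition 9, we may assume that $d$ exceeds a large absolute constant. In this section all constants $C$ are absolute, and $\|F\|$ denotes the mass of a positive measure $F$.

The inequality $\mu_r*u\le u$ is preserved when $u$ is convolved with a positive measure. So we can treat one dyadic range of radii at a time and then convolve the results.

**Proposition 11.** *There is a measure $g=\delta_0+g'$, with $0\le g'\in L^1\cap L^\infty$ and $\log\|g\|\le Cd^{5/6}\log^2d$, such that*
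$$\mu_r*G*g\le G*g\qquad\text{for }1\le r\le2.$$

Let $\omega$ be the uniform probability density on the isotropic ball $\sqrt{d+2}\,B$. Put
$$\mathcal F=\{\mu_r:1\le r\le2\}\cup\{\omega\},\qquad Tf=\sup_{\nu\in\mathcal F}\nu*f.$$
The operator $T$ is monotone, and $T(F*f)\le F*Tf$ for positive measures $F$. Let $\phi_t$ be the centered Gaussian density with covariance $t^2I$. Set
$$\eta=d^{-1/6},\qquad k_n=\min(n,d),\qquad t_n=\eta\sqrt{\frac{nk_n}{72d}}.$$

The first lemma inserts a Gaussian factor at a cost that is subexponential in $d$.

**Lemma 12.** *If $f$ is a convolution of $n\ge1$ members of $\mathcal F$, then $f\le2e^{6\eta d}\,\tilde f*\phi_{t_n}$ for some probability density $\tilde f$.*

*Proof.* By Prékopa's theorem, $f=f(0)e^{-V}$ with $V$ even and convex, and $V\ge V(0)=0$. Let $X$ have density $f$. Since $V(x/2)\le V(x)/2$, we have $\mathbb Ee^{V(X)/2}\le2^d$. Therefore
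$$\mathbb P(V(X)>5d)\le(2e^{-5/2})^d<4^{-d}.$$

Write $X$ as a sum of $n$ independent vectors with densities in $\mathcal F$. Split them into $k=k_n$ groups, each of size at least $n/(2k)$. In a unit direction $\theta$, the sum of a group is symmetric and log-concave, with standard deviation $\tau\ge\sqrt{n/(2k)}$. A log-concave density on $\mathbb R$ with standard deviation $\tau$ is bounded by $1/\tau$ [LV]. So the sum exceeds $\tau/4$ with probability at least $1/4$. By independence,
$$\mathbb P\big(X\cdot\theta\ge\sqrt{nk/32}\big)\ge4^{-k}\ge4^{-d}.$$
The convex set $\{V\le5d\}$ therefore meets every half-space $\{x\cdot\theta\ge\sqrt{nk/32}\}$. Hence it contains $\rho B$, where $\rho=\sqrt{nk}/6$.

For $|z|\le\eta\rho$, convexity gives
$$V\Big(\frac{x-z}{1+\eta}\Big)\le\frac{V(x)+\eta V(-z/\eta)}{1+\eta}\le V(x)+5\eta d.$$
Thus $\tilde f=(1+\eta)^{-d}f(\cdot/(1+\eta))$ satisfies $\tilde f(x-z)\ge e^{-6\eta d}f(x)$ for these $z$. By Chebyshev's inequality, $\phi_{t_n}$ gives mass at least $1/2$ to $\eta\rho B$. ∎

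A Gaussian factor allows us to round the radii to a coarse grid. Since convolutions commute, we then need to count only multisets of radii, rather than sequences.

**Lemma 13.** *There are $N\ge1$, $R\ge d^4$ and a positive measure $F$ such that $T^N\delta_0\le F*\phi_R$ and $\log\|F\|\le Cd^{5/6}\log^2d$.*

*Proof.* Fix an integer $m\ge1$, and put $r_j=1+j/m$ for $0\le j\le m$. Let $r=(1-\theta)r_j+\theta r_{j+1}$ with $0\le\theta\le1$. Then
$$\phi_t(x-ry)=\exp\Big(\frac{\theta(1-\theta)|y|^2}{2m^2t^2}\Big)\,\phi_t(x-r_jy)^{1-\theta}\,\phi_t(x-r_{j+1}y)^\theta.$$
By (2) and the arithmetic–geometric mean inequality,
$$\mu_r*\phi_t\le\lambda\big((1-\theta)\mu_{r_j}+\theta\mu_{r_{j+1}}\big)*\phi_t,\qquad\lambda=e^{d^2/(mt)^2}.\tag{7}$$

Let $S_n$ be the sum of all convolution monomials of degree $n$ in $\mu_{r_0},\dots,\mu_{r_m},\omega$, with each multi-index counted once. It has $\binom{n+m+1}n$ terms. For each of the $m+2$ generators $\nu$ we have $\nu*S_n\le S_{n+1}$. So (7) gives $T(S_n*\phi_t)\le\lambda S_{n+1}*\phi_t$, and by induction
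$$T^n\phi_t\le\lambda^nS_n*\phi_t.\tag{8}$$

Let $n$ be a power of two with $2\le n\le2d^9$. Choose $t=t_{n/2}$, which is at least $t_n/2$, and $m=\lceil d^{5/4}k_n^{-1/2}\rceil$. Then
$$n\log\lambda\le\frac{288\,d^3}{m^2\eta^2k_n}\le288\,d^{5/6}.$$
If $n\ge d^{5/6}$, then $m\le d^{5/6}+1$. So in all cases
$$\log\binom{n+m+1}n\le\min(n,m+1)\log(n+m+1)\le Cd^{5/6}\log d.$$
Apply Lemma 12 to each monomial in (8), and absorb $\phi_t$ into the remaining factor. We obtain positive measures $F_n$ with
$$T^n\phi_{t_{n/2}}\le F_n*\phi_{t_n},\qquad\log\|F_n\|\le Cd^{5/6}\log d.\tag{9}$$

To start the iteration, note that $\mu_r\le(r'/r)^d\mu_{r'}$ for $r\le r'$. Hence $T\delta_0\le\omega+e\sum_{j=1}^d\mu_{1+j/d}$. Lemma 12 gives $T\delta_0\le F_1*\phi_{t_1}$ with $\log\|F_1\|\le Cd^{5/6}$.

Now apply (9) for $n=2,4,8,\dots$, stopping at the first $n\ge d^9$. This takes $O(\log d)$ steps, and at the end $R=t_n\ge d^4$. ∎

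*Proof of Proposition 11.* Take $N,R,F$ from Lemma 13. Put
$$W=c\,(R^2+|x|^2)^{-(d-2)/2},\qquad\psi=-\Delta W=c\,d(d-2)R^2(R^2+|x|^2)^{-(d+2)/2},$$
with $c$ chosen so that $\int\psi=1$. Then $W=G*\psi$ and $\psi=\int_0^\infty\phi_{R/\sqrt{2s}}\,e^{-s}ds$. For $1-1/d\le2s\le1$ we have $\phi_{R/\sqrt{2s}}\ge\frac12\phi_R$. Hence
$$\phi_R\le8d\,\psi.\tag{10}$$

For $|z|\le4d$, the fourth derivative of $W$ at $x+z$ in any unit direction has absolute value at most $Cd^4c\,(R^2+|x|^2)^{-(d+2)/2}$. Let $\nu=\mu_r$ with $0<r\le2$, or let $\nu=\omega$ and $r=1$. Taylor's formula and (2) give
$$\big|W-\nu*W-\tfrac12r^2\psi\big|\le Cr^4d^6R^{-2}\psi.$$
Since $R\ge d^4$, it follows that
$$\tfrac14r^2\psi\le W-\nu*W\le r^2\psi.\tag{11}$$

Define the positive measure
$$v=\sum_{j=0}^{N-1}T^j\delta_0+32d\,F*W.$$
By (10), (11) and Lemma 13, every $\nu\in\mathcal F$ satisfies
$$\nu*v\le v-\delta_0+T^N\delta_0-8d\,F*\psi\le v-\delta_0.\tag{12}$$
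Put $g=v-\omega*v$. By (12), $g=\delta_0+g'$ with $g'\ge0$, and $g'$ is a bounded function. The finite measure $\sum_{j<N}T^j\delta_0$ contributes zero to the total mass of $g$. So (11) gives $\|g\|\le32d\|F\|$.

Since $d\ge5$, the function $G*W$ is bounded, so $G*v$ is finite away from the origin. We may therefore write
$$G*g=(G-\omega*G)*v.$$
The first factor is nonnegative. Hence (12) gives $\mu_r*G*g\le G*g$ for $1\le r\le2$. ∎

*End of the proof of Theorem 3.* Let $g_j=\delta_0+g_j'$ be the image of $g$ under $x\mapsto2^jx$. Define
$$u_0=W,\qquad u_J=W*g_0*\cdots*g_{J-1}=\psi*G*g_0*\cdots*g_{J-1}.$$
For $r\le1$ we have $\mu_r*u_J\le u_J$ by (11). The same holds for $2^j\le r\le2^{j+1}$ with $0\le j<J$, by Proposition 11 and scaling, because $u_J$ is the convolution of $G*g_j$ with a positive measure. Thus $\mu_r*u_J\le u_J$ for all $r\le2^J$.

Suppose that $d(1-1/p)>2+\log_2\|g\|$. Then $p>d/(d-2)$, so $W$ and $G*g'$ lie in $L^p$. Moreover
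$$u_{J+1}-u_J=\psi*g_0*\cdots*g_{J-1}*(G*g_J')\ge0,$$
$$\|u_{J+1}-u_J\|_p\le\|g\|^J\,2^{J(2-d+d/p)}\,\|G*g'\|_p.$$
These norms are summable. So $u_J$ converges in $L^p$ to a function $u\ge W>0$ with $\mu_r*u\le u$ for all $r$. Consequently
$$\frac1{q_K}\ge1-\frac{2+\log_2\|g\|}d\ge1-C\,\frac{\log^2d}{d^{1/6}}.\qquad∎$$

## 7. Proof of Theorem 4

In isotropic position, $K=[-\sqrt3,\sqrt3]\times\sqrt{d+1}\,B^{d-1}$. The function $(x_1,x')\mapsto|x'|^{3-d}$ lies in $\mathcal S_K$. Hence
$$p_K\le\frac{d-1}{d-3}=\frac d{d-2-2/(d-1)}.\tag{13}$$

Let $h=|x|^{2-d}$ and $r=1/(2\sqrt{d+4})$, so that $rK\subset\frac12B$. Let $\sigma$ be the uniform probability measure on the unit sphere, and put $\Phi=\mu_r*h-1$ there. By Newton's theorem, $\int\Phi\,d\sigma=0$. We first show that $\int|\Phi|\,d\sigma$ is bounded below by an absolute constant.

For the harmonic polynomial $P(x)=\operatorname{Re}(x_1+ix_2)^4$, the single-layer potential formula gives
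$$\int|x-y|^{2-d}P(x)\,d\sigma(x)=\frac{d-2}{d+6}P(y)\qquad(|y|<1).$$
Also $\mathbb EP(Y)=\frac95-6+3\frac{d+1}{d+3}\le-\frac65$. Therefore $|\int\Phi P\,d\sigma|\ge cd^{-2}$.

For $|y|\le1/2$ and $|x|=1$, the kernel $|x-y|^{2-d}$ is at most three times the Poisson kernel. The exit time $\tau$ of Brownian motion from $B$ has mean at most $1/d$ from every starting point. The Markov property then gives $\mathbb E\tau^4\le24d^{-4}$. Applying the Burkholder–Davis–Gundy inequality to the first two coordinates, we get
$$\int|x-y|^{2-d}P(x)^2\,d\sigma(x)\le C(y_1^8+y_2^8+d^{-4}).$$
Use this at $y=0$ and at $y=rY$, noting that $\mathbb EY_i^8\le C$ by Section 2. It gives $\int|\Phi|P^2\,d\sigma\le Cd^{-4}$. By Cauchy–Schwarz, $\int|\Phi|\,d\sigma\ge4c_0$ for an absolute constant $c_0>0$. Thus
$$\int\max(1,\mu_r*h)\,d\sigma\ge1+2c_0.$$

Let $u\in\mathcal S_K$ be nonzero. By the minimum principle, we may multiply $u$ by a constant so that $u\ge h$ on $\{|x|\ge1/2\}$. Then $u\ge\max(1,\mu_r*h)$ on the unit sphere. Comparison with the exterior Poisson integral gives
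$$u(x)\ge(1+2c_0)\frac{|x|^2-1}{(|x|+1)^d}\ge(1+c_0)h(x)\qquad\text{for }|x|\ge d^2/2,$$
provided $d$ is large.

Rescaling by $d^2$ and iterating, we find that $u(x)\ge c\,|x|^{2-d+\beta}$ for $|x|\ge1$, where $\beta=\log(1+c_0)/(2\log d)$. Hence $q_K\ge d/(d-2-\beta)$. For large $d$ we have $\beta>2/(d-1)$, so (13) gives $p_K<q_K$. ∎
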